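\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Len}{\mathcal{L}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title{Geodesic flows or Anosov maps with algebraic multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An entire or rational map with integer multipliers is a quotient of an affine map. We establish this kind of rigidity in smooth dynamics. If the multipliers of an area-preserving Anosov map of the $2$-torus are algebraic numbers of bounded degree whose heights grow at most linearly with the period, then the map is smoothly conjugate to a linear one. If the multipliers, or the exponentials of the lengths, of the closed geodesics of a negatively curved surface have this property, then the curvature is constant. We deduce a global rigidity theorem for the unmarked length spectrum: a negatively curved surface with the same set of lengths as a hyperbolic surface with algebraic traces, for instance an arithmetic one, is itself hyperbolic. Among real-analytic metrics, the same holds for a Baire generic hyperbolic surface.
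\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi$ be a smooth volume-preserving Anosov flow on a closed $3$-manifold, and let $\gamma$ be a periodic orbit, which we allow to be traversed several times. We write $\ell(\gamma)$ for its \emph{period}. The differential of the return map along $\gamma$ has exactly one eigenvalue $\lambda(\gamma)$ outside the unit circle, called the \emph{multiplier} of $\gamma$. We will consider two kinds of flows:
\begin{itemize}
\item the geodesic flow of a metric $g$ of negative curvature on a surface, whose periods are the lengths of the closed geodesics,
\item the suspension of an Anosov diffeomorphism $f$ of $\mathbb{T}^{2}$ that preserves a smooth area form, whose periods and multipliers are those of $f$.
\end{itemize}
Throughout, smooth means $C^{\infty}$, surfaces are closed, connected and oriented, and a \emph{hyperbolic} metric has curvature $-1$.

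Each class has its homogeneous members, namely the metrics of constant curvature and the linear automorphisms, and these often have arithmetic multipliers. For a linear automorphism, $\lambda(\gamma) +\lambda(\gamma)^{-1}$ is always an integer. For a hyperbolic surface $\Gamma \backslash \mathbb{H}^{2}$, we have $\lambda(\gamma) = e^{\ell(\gamma)}$, and $2 \cosh(\ell(\gamma)/2)$ is up to sign the trace of an element of $\Gamma$.

In one complex variable, arithmetic multipliers characterize the homogeneous maps. The following was conjectured by Milnor~\cite{M2006} for rational maps. It was proved in that case by Ji and Xie, and extended to entire maps by Buff, Gauthier, Huguin and Raissy.

\begin{theorem}[\cite{JX2023, BGHR2022}]
\label{theorem:holomorphic}
The only nonlinear entire or rational maps with all their multipliers in the ring of integers of an imaginary quadratic field are the power maps, the Chebyshev maps and the Latt\`{e}s maps.
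\end{theorem}

For rational maps, Huguin~\cite{H2023} replaced this ring by any number field, and Ji, Xie and Zhang~\cite{JXZ2023} showed that the moduli of the multipliers suffice. For entire maps, Buff, Gorbovickis and Huguin~\cite{BGH2023} showed that the number field version is false. For multiplier rigidity in two complex variables, see~\cite{CD2026}. These works leave two basic questions. Is the phenomenon specific to holomorphic dynamics? And what is the right arithmetic hypothesis for systems that are not algebraic?

We answer both questions for the flows above. Let $h$ be the absolute logarithmic Weil height. We call a family of numbers $\left( x_{\gamma} \right)$, indexed by the periodic orbits, \emph{tame} if they are algebraic and there is a constant $C$ such that
\[ \left[ \Q\left( x_{\gamma} \right) : \Q \right] \leq C \quad \text{and} \quad h\left( x_{\gamma} \right) \leq C \ell(\gamma) \quad \text{for all } \gamma \, \text{.} \]
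The numbers $x_{\gamma}$ need not be integral, and need not lie in a common number field. If $\lambda(\gamma) +\lambda(\gamma)^{-1} \in \Z$ for all $\gamma$, then the multipliers are tame.

\begin{theorem}
\label{theorem:maps}
Assume that $f$ is a smooth area-preserving Anosov diffeomorphism of $\mathbb{T}^{2}$ whose multipliers are tame. Then $f$ is smoothly conjugate to a linear automorphism.
\end{theorem}

\begin{theorem}
\label{theorem:flows}
Assume that $g$ is a smooth metric of negative curvature on a surface, and that one of the families $\left( \lambda(\gamma) \right)$ and $\left( e^{\ell(\gamma)} \right)$ is tame. Then $g$ has constant curvature.
\end{theorem}

Our main application is to the inverse problem for the length spectrum. Denote by $\Len(g) \subset \R$ the set of all the numbers $\ell(\gamma)$. Otal~\cite{O1990} and Croke~\cite{C1990} proved that $g$ is determined by its \emph{marked} length spectrum, in which each length is labelled by its free homotopy class. Without the marking, the problem is much less understood. Guillemin and Kazhdan~\cite{GK1980} ruled out nontrivial deformations with constant spectrum, while Vign\'{e}ras~\cite{V1980} found non-isometric hyperbolic surfaces with the same spectrum. For expanding circle maps, Drach and Kaloshin~\cite{DK2025} obtained a local unmarked rigidity theorem. The first global question is whether the set $\Len(g)$ detects constant curvature.

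We say that a hyperbolic surface $X = \Gamma \backslash \mathbb{H}^{2}$ is \emph{algebraic} if the elements of $\Gamma$ have algebraic traces. All arithmetic surfaces are algebraic. Algebraic surfaces are dense in every Teichm\"{u}ller space, since the latter is a semialgebraic set defined over $\Q$ in trace coordinates.

\begin{theorem}
\label{theorem:lengths}
Assume that $X$ is an algebraic hyperbolic surface and $g$ is a smooth metric of negative curvature on a surface of any genus.
\begin{enumerate}
\item If $\Len(g) \subset \Len(X)$, then $g$ has constant curvature $-1/c^{2}$ for some integer $c \geq 1$.
\item If $\Len(g) = \Len(X)$, then $g$ is hyperbolic. In each genus, there are only finitely many such metrics up to isometry.
\end{enumerate}
\end{theorem}

Every integer $c$ occurs in (1), by rescaling $X$. The metric $g$ is not assumed to be close to a hyperbolic one. Moreover, multiplicities are ignored, so the hypothesis gives no direct access to the entropy or the zeta function of $g$. We know of no earlier example of a hyperbolic surface whose set of lengths forces constant curvature. The question of what $\Len(X)$ says about the arithmeticity of $X$, when the curvature is already known to be constant, is a different one; see~\cite{GL2008, Hao2025, B2026}.

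For analytic metrics, the result spreads to most hyperbolic surfaces.

\begin{theorem}
\label{theorem:generic}
Every Teichm\"{u}ller space contains a dense $G_{\delta}$ set of surfaces $X$ such that both conclusions of Theorem~\ref{theorem:lengths} hold for all real-analytic metrics $g$ of negative curvature.
\end{theorem}

We do not know whether Theorem~\ref{theorem:lengths} holds for every hyperbolic surface $X$, and we do not treat higher dimensions.

\begin{remark}
The bound on heights cannot be removed from Theorem~\ref{theorem:flows}, for a reason similar to that in~\cite{BGH2023}. Start from a metric of nonconstant negative curvature and enumerate its primitive unoriented closed geodesics. At step $n$, multiply the metric by a conformal factor close to $1$, which differs from $1$ only in a disk that meets the $n$th geodesic and avoids the previous ones. This can be done so that the $n$th length lands in $\log \Q_{>0}$. If the perturbations decrease fast enough, the limit is a smooth metric of nonconstant negative curvature with $e^{\ell(\gamma)} \in \Q$ for all $\gamma$.
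\end{remark}

Our starting point is the strategy of~\cite{JX2023, BGHR2022}: one follows a sequence of periodic orbits that accumulates on a homoclinic orbit, and one turns an asymptotic expansion into an exact equation. There, this is done by means of the discreteness of the ring of integers and the identity principle, and neither is available here. We use instead an auxiliary polynomial and Liouville's inequality to obtain an algebraic relation between Taylor series. We then show that the first Birkhoff invariant of a periodic orbit, unless it vanishes, makes these series too transcendental for any such relation. The fact that Birkhoff invariants appear in the lengths of orbits near a homoclinic one is due, for billiards with a marking, to De Simoi, Kaloshin and Leguil~\cite{DKL2023}, following their work with B\'{a}lint~\cite{BDKL2020}. The last step is a theorem of Hurder and Katok~\cite{HK1990}.

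Section~\ref{section:preliminaries} contains a criterion for homogeneity and the arithmetic lemmas. The theorems are proved in Section~\ref{section:proof}.

\section{Homogeneous systems and algebraic values}
\label{section:preliminaries}

From now on, $\varphi$ is one of our two kinds of flows. The multipliers of a geodesic flow on an oriented surface are positive. In the case of a map, we arrange that they are positive by suspending $f^{\circ 2}$ instead of $f$. This changes neither the tameness of the multipliers nor the invariant foliations.

\subsection{The Birkhoff invariant}

The return maps of $\varphi$ preserve an area form on the transversals. For a geodesic flow, it is the restriction of $d\alpha$, where $\alpha$ is the Liouville contact form. Let $\gamma$ be a periodic orbit. By Sternberg's normal form theorem~\cite{S1959} (see also~\cite{BLW1996}), a transversal $\Pi$ to $\gamma$ has smooth coordinates $(x, y)$, centered on $\gamma$, in which the area form is $dx \wedge dy$ and the return map along $\gamma$ is
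\begin{equation}
\label{equation:normal}\tag{N}
P(x, y) = \left( x e^{-\theta(x y)}, y e^{\theta(x y)} \right) \, \text{,}
\end{equation}
where $\theta$ is smooth and $e^{\theta(0)} = \lambda(\gamma)$. The number $\beta(\gamma) = \theta^{\prime}(0)$ is the \emph{first Birkhoff invariant} of $\gamma$.

\begin{lemma}[\cite{HK1990, G1987, A1968}]
\label{lemma:criterion}
Suppose that $\beta(\gamma) = 0$ for every periodic orbit $\gamma$. Then the weak stable and weak unstable foliations of $\varphi$ are smooth. Consequently, $g$ has constant curvature in the case of a geodesic flow, and $f$ is smoothly conjugate to a linear automorphism in the case of a map.
\end{lemma}

\begin{remark}
Hurder and Katok~\cite[Section~3]{HK1990} prove that the weak foliations are smooth when the \emph{Anosov cocycle} vanishes on all periodic orbits. Its value on $\gamma$ is a normalized third derivative of the return map, in area-preserving coordinates that straighten the invariant manifolds and linearize the map on them. In the coordinates of~\eqref{equation:normal}, this value is a nonzero multiple of $\beta(\gamma)$. The consequence for geodesic flows is due to Ghys~\cite{G1987}, and the one for maps to Avez~\cite{A1968} (see also~\cite{G1993}).
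\end{remark}

\subsection{Smooth functions with algebraic values}

We use the following standard properties of heights (see~\cite[Chapter~3]{W2000}). If $Q \in \Z\left[ w_{1}, \dotsc, w_{k} \right]$ has degree at most $D$ in each variable and $\lVert Q \rVert$ is the sum of the absolute values of its coefficients, then
\[ h\left( Q\left( x_{1}, \dotsc, x_{k} \right) \right) \leq \log \lVert Q \rVert +D \sum_{j} h\left( x_{j} \right) \, \text{.} \]
For every algebraic number $x \neq 0$, we have $h\left( x^{m} \right) = \lvert m \rvert h(x)$ for $m \in \Z$, and \emph{Liouville's inequality} $\log \lvert x \rvert \geq -[\Q(x) : \Q] \, h(x)$.

The next lemma is proved by the method of auxiliary functions from transcendence theory. As in the work of Bombieri and Pila~\cite{BP1989}, it needs only smoothness.

\begin{lemma}
\label{lemma:dependence}
Let $0 < \mu < 1$, and set $p_{m} = \left( \mu^{m}, m \mu^{m} \right) \in \R^{2}$. Suppose that $\Phi_{0}, \Phi_{1}, \Phi_{2}$ are smooth real functions near the origin of $\R^{2}$ and that, for some constant $C$ and all large $m$, each $\Phi_{j}\left( p_{m} \right)$ is algebraic, of degree at most $C$ and height at most $C m$. Then the Taylor series of $\Phi_{0}, \Phi_{1}, \Phi_{2}$ at the origin are algebraically dependent over $\R$.
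\end{lemma}

\begin{proof}
Suppose that they are independent, and write $(t, u)$ for the coordinates on $\R^{2}$. Fix an integer $D$, large in terms of $C$ and $\mu$. Let $E$ be the space of functions $Q\left( \Phi_{0}, \Phi_{1}, \Phi_{2} \right)$, where $Q$ is a real polynomial of degree at most $D$ in each variable. If $Q \neq 0$, this function has a nonzero Taylor series. In particular, $E$ has dimension $n = (D +1)^{3}$.

We first show that, for all large integers $M$, no nonzero element of $E$ vanishes at all the points $p_{m}$ with $M \leq m \leq 2 M$. Let $F \in E \setminus \lbrace 0 \rbrace$, let $k$ be its order of vanishing at the origin, and let $e$ be the largest power of $u$ in its Taylor term of degree $k$. Then $F\left( p_{m} \right)$ is asymptotic to a nonzero multiple of $m^{e} \mu^{k m}$. By Gaussian elimination, $E$ has a basis $F_{1}, \dotsc, F_{n}$ such that
\[ F_{i}\left( p_{m} \right) \sim m^{e_{i}} \mu^{k_{i} m} \quad \text{as} \quad m \rightarrow +\infty \, \text{,} \]
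where the pairs $\left( k_{i}, e_{i} \right)$ are distinct and $k_{1} \geq \dotsb \geq k_{n}$. Set $s_{j} = 1 +j/n$ and $m_{j} = \lfloor s_{j} M \rfloor$ for $1 \leq j \leq n$. By the rearrangement inequality, $\sum_{i} k_{i} m_{\sigma(i)}$ is minimal for the permutations $\sigma$ such that $k_{\sigma(i)} = k_{i}$ for all $i$, and it exceeds its minimum by at least $M/n -1$ for all the others. Expanding the determinant, we get
\[ \lim_{M \rightarrow +\infty} \frac{\det\left( F_{i}\left( p_{m_{j}} \right) \right)_{i, j}}{M^{\sum e_{i}} \mu^{\sum k_{i} m_{i}}} = \prod_{k} \det\left( s_{j}^{e_{i}} \right)_{i, j \, : \, k_{i} = k_{j} = k} \, \text{.} \]
In each factor, the $e_{i}$ are distinct and the $s_{j}$ are distinct and positive, so the factor is nonzero by Descartes' rule of signs. This proves our assertion.

We now construct an element of $E$ that contradicts it. Set
\[ N = \left\lfloor D^{5/4} \right\rfloor \, \text{,} \quad r = \frac{N (N +1)}{2} \, \text{,} \quad H = \left\lfloor e^{D M} \right\rfloor \, \text{,} \]
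so that $n/r \geq D^{1/2}$. Below, implied constants may depend on $D$ but not on $M$. There are $(H +1)^{n}$ polynomials $Q$ with coefficients in $\lbrace 0, \dotsc, H \rbrace$. For each of them, the $r$ Taylor coefficients of order less than $N$ of $Q\left( \Phi_{0}, \Phi_{1}, \Phi_{2} \right)$ are $O(H)$. By the pigeonhole principle, there is a polynomial $Q \neq 0$, with integer coefficients bounded by $H$ in absolute value, such that these Taylor coefficients of $F = Q\left( \Phi_{0}, \Phi_{1}, \Phi_{2} \right)$ are all $O\left( H^{1 -n/r} \right)$. For $M \leq m \leq 2 M$, Taylor's formula gives
\[ F\left( p_{m} \right) = O\left( H^{1 -D^{1/2}} +H \left( M \mu^{M} \right)^{N} \right) \, \text{.} \]
As $D$ is large, it follows that, for all large $M$,
\begin{equation}
\label{equation:small}
\left\lvert F\left( p_{m} \right) \right\rvert \leq \exp\left( -\tfrac{1}{2} \lvert \log \mu \rvert \, D^{5/4} M \right) \, \text{.}
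\end{equation}
On the other hand, $F\left( p_{m} \right)$ is an algebraic number of degree at most $C^{3}$ and height at most $\log(n H) +6 C D M \leq (6 C +2) D M$. If it is nonzero, then
\[ \left\lvert F\left( p_{m} \right) \right\rvert \geq \exp\left( -C^{3} (6 C +2) D M \right) \]
by Liouville's inequality, which is incompatible with~\eqref{equation:small} for $D$ large. Hence $F$ vanishes at $p_{m}$ for $M \leq m \leq 2 M$, and this is the desired contradiction.
\end{proof}

\subsection{Algebraic hyperbolic surfaces}

We normalize the absolute values $\lvert \cdot \rvert_{v}$ of a number field so that they extend the usual ones on $\Q$.

\begin{lemma}
\label{lemma:traces}
Suppose that $X$ is an algebraic hyperbolic surface. There exist a number field $K \subset \C$, a finite set $\Sigma$ of places of $K$ containing the Archimedean ones, and a constant $C$ such that, for every $\ell \in \Len(X)$, the number $s = 2 \cosh(\ell/2)$ satisfies
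\[ s \in K \, \text{,} \quad \lvert s \rvert_{v} \leq e^{C \ell} \text{ for } v \in \Sigma \, \text{,} \quad \lvert s \rvert_{v} \leq 1 \text{ for } v \notin \Sigma \, \text{.} \]
In particular, $e^{\ell}$ has bounded degree and height $O(\ell)$.
\end{lemma}

\begin{proof}
A lift of $\pi_{1}(X)$ to $\SL_{2}(\R)$ is finitely generated, non-elementary and has algebraic traces. It is therefore conjugate in $\SL_{2}(\C)$ to a subgroup of $\SL_{2}(K)$ for some number field $K$ (see~\cite[Section~3.2]{MR2003}). Choose $\Sigma$ so that a finite symmetric set of generators is integral outside $\Sigma$. As $X$ is compact, a closed geodesic of length $\ell$ is represented by a word of length $O(\ell)$, whose trace is $\pm s$. This gives the bounds on $s$. The last assertion follows because $e^{\ell/2}$ is a root of $w^{2} -s w +1$.
\end{proof}

The following lemma will determine the value of the curvature.

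\begin{lemma}
\label{lemma:scaling}
Suppose that $X$ and $Y$ are hyperbolic surfaces, $X$ is algebraic and $c \cdot \Len(Y) \subset \Len(X)$ for some $c > 0$. Then $c$ is an integer.
\end{lemma}

\begin{proof}
After conjugation, a lift of $\pi_{1}(Y)$ to $\SL_{2}(\R)$ contains a diagonal matrix $A$ with entries $\Lambda > 1$ and $\Lambda^{-1}$, and a matrix $B$ that does not commute with $A$. The axes of $A$ and $B A B^{-1}$ have no common endpoint, so the four entries of $B$ are nonzero. Thus its diagonal entries $p, q$ satisfy $p q \notin \lbrace 0, 1 \rbrace$. Changing the sign of $B$, we may assume that $p > 0$. For $\operatorname{Re} z$ large, the equation
\begin{equation}
\label{equation:cosh}
2 \cosh w = p e^{z} +q e^{-z}
\end{equation}
has a solution $w(z) = z +\log p +o(1)$ such that $w(z) -z$ is a holomorphic function of $e^{-2 z}$ near $0$. Hence
\[ F(z) = 2 \cosh(c w(z)) = \sum_{k \geq 1} a_{k} e^{\nu_{k} z} \, \text{,} \]
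a finite or infinite sum in which $a_{k} \neq 0$ and the exponents $\nu_{1} > \nu_{2} > \dotsb$ belong to $\lbrace \pm c -2 j : j \in \Z_{\geq 0} \rbrace$. In particular, $\nu_{k} \leq c +2 -k$.

We show that the sum is finite. For large $m$, the geodesic represented by $A^{m} B$ has length $2 w(m \log \Lambda) = O(m)$, so Lemma~\ref{lemma:traces} applies to $s_{m} = F(m \log \Lambda)$. Consider the Hankel determinants $\Delta_{n}(m) = \det\left( s_{m +i +j} \right)_{0 \leq i, j < n}$. If the sum is infinite, the Cauchy--Binet formula gives, for each fixed $n$,
\[ \Delta_{n}(m) \sim \prod_{k \leq n} a_{k} \Lambda^{\nu_{k} m} \prod_{j < k \leq n} \left( \Lambda^{\nu_{j}} -\Lambda^{\nu_{k}} \right)^{2} \quad \text{as} \quad m \rightarrow +\infty \, \text{.} \]
Thus, for large $m$, the number $\Delta_{n}(m) \in K$ is nonzero. It is integral outside $\Sigma$ and at most $e^{C^{\prime} n m}$ at the places of $\Sigma$, where $C^{\prime}$ does not depend on $n$. The product formula then shows that $\nu_{1} +\dotsb +\nu_{n} \geq -C^{\prime \prime} n$, with $C^{\prime \prime}$ independent of $n$. This fails for large $n$. So the sum is finite, and $F$ extends to an entire function.

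Finally, regard $z$ as a function of $w$ by~\eqref{equation:cosh}. It can be continued along every path that avoids the discrete set $\left\lbrace \cosh^{2} w = p q \right\rbrace$, and the identity $F(z(w)) = 2 \cosh(c w)$ persists. Since $p q \neq 1$, we can continue it to $w = i \pi$, where it is locally a function of $\cosh w$, and therefore even in $w -i \pi$. So $\cosh(c w)$ is even in $w -i \pi$, which means that $\sin(\pi c) = 0$.
\end{proof}

\section{Proof of the results}
\label{section:proof}

By Lemma~\ref{lemma:criterion}, Theorems~\ref{theorem:maps} and~\ref{theorem:flows} reduce to the statement below, from which we will also derive Theorems~\ref{theorem:lengths} and~\ref{theorem:generic}.

\begin{proposition}
\label{proposition:birkhoff}
Assume that the multipliers of $\varphi$ are tame, or that $\varphi$ is a geodesic flow and the family $\left( e^{\ell(\gamma)} \right)$ is tame. Then $\beta(\gamma) = 0$ for every periodic orbit $\gamma$.
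\end{proposition}

Fix a periodic orbit $\gamma$ and coordinates as in~\eqref{equation:normal}. Choose a square centered at the origin on which~\eqref{equation:normal} holds and $\theta(x y) > 0$. Set
\[ \mu = e^{-\theta(0)} = \lambda(\gamma)^{-1} \, \text{,} \quad \beta = \beta(\gamma) \, \text{,} \quad p_{m} = \left( \mu^{m}, m \mu^{m} \right) \, \text{.} \]

\subsection{A sequence of periodic orbits}

As $\varphi$ is transitive, $\gamma$ has a homoclinic orbit. This orbit meets the interior of our square at a point $\left( 0, y_{0} \right)$, and later at a point $\left( x_{0}, 0 \right)$, with $x_{0}, y_{0} \neq 0$. Following the flow, we get an area-preserving map $G = \left( G_{1}, G_{2} \right)$ from a neighborhood of $\left( 0, y_{0} \right)$ to a neighborhood of $\left( x_{0}, 0 \right)$. Define
\[ \xi = x_{0} y_{0} \quad \text{and} \quad \kappa = \frac{\partial G_{2}}{\partial y}\left( 0, y_{0} \right) \, \text{.} \]
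We have $\xi \neq 0$, and $\kappa \neq 0$ because the weak stable and unstable foliations are transverse. By the implicit function theorem, there are smooth functions $a(\varepsilon)$ and $b(\varepsilon)$ near $0$ such that
\begin{equation}
\label{equation:closing}
G(\varepsilon a, b) = (a, \varepsilon b) \, \text{,} \quad a(0) = x_{0} \, \text{,} \quad b(0) = y_{0} \, \text{.}
\end{equation}
Indeed, the Jacobian of this system with respect to $(a, b)$ is $-\kappa$ at $\varepsilon = 0$. Put $I(\varepsilon) = \varepsilon a(\varepsilon) b(\varepsilon)$, and write
\[ \theta(I(\varepsilon)) = \theta(0) -\varepsilon U(\varepsilon) \, \text{,} \quad \text{with } U \text{ smooth and } U(0) = -\beta \xi \, \text{.} \]
Using the implicit function theorem again, let $\eta(t, u)$ be the smooth function near the origin of $\R^{2}$ such that
\begin{equation}
\label{equation:eta}\tag{E}
\eta = \exp\left( u \eta \, U(t \eta) \right) \quad \text{and} \quad \eta(0, 0) = 1 \, \text{.}
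\end{equation}

For large $m$, set $\varepsilon_{m} = \mu^{m} \eta\left( p_{m} \right)$. By~\eqref{equation:eta}, we have
\[ e^{-m \theta\left( I\left( \varepsilon_{m} \right) \right)} = \mu^{m} e^{m \varepsilon_{m} U\left( \varepsilon_{m} \right)} = \varepsilon_{m} \, \text{.} \]
Since $P$ preserves $x y$, it follows that $P^{\circ m}(a, \varepsilon b) = (\varepsilon a, b)$ for $\varepsilon = \varepsilon_{m}$. The intermediate points stay in the square, because $\lvert x \rvert$ decreases and $\lvert y \rvert$ increases along the way. By~\eqref{equation:closing}, the point $(a, \varepsilon b)$ is then fixed by $G \circ P^{\circ m}$. It lies on a periodic orbit $\gamma_{m}$ of $\varphi$, with $\ell\left( \gamma_{m} \right) = O(m)$.

We now compute the multiplier and the period of $\gamma_{m}$. Write $\eta_{0}(u) = \eta(0, u)$, and note that
\begin{equation}
\label{equation:variables}
\varepsilon_{m} = t \eta(t, u) \quad \text{and} \quad m \varepsilon_{m} = u \eta(t, u) \quad \text{at} \quad (t, u) = p_{m} \, \text{.}
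\end{equation}

\begin{claim}
\label{claim:multiplier}
There is a smooth function $\Theta$ near the origin of $\R^{2}$ such that
\[ \mu^{m} \left( \lambda\left( \gamma_{m} \right) +\lambda\left( \gamma_{m} \right)^{-1} \right) = \Theta\left( p_{m} \right) \quad \text{and} \quad \Theta(0, u) = \kappa \, \frac{1 +\beta \xi u \eta_{0}(u)}{\eta_{0}(u)} \, \text{.} \]
\end{claim}

\begin{proof}
Let $\varepsilon = \varepsilon_{m}$ and $v = m \varepsilon_{m}$, and abbreviate $\theta^{\prime}(I(\varepsilon))$ to $\theta^{\prime}$. Differentiating $P^{\circ m}(x, y) = \left( x e^{-m \theta(x y)}, y e^{m \theta(x y)} \right)$, we find
\[ \varepsilon \, DP^{\circ m}(a, \varepsilon b) = \begin{pmatrix} \varepsilon^{2} \left( 1 -v \theta^{\prime} a b \right) & -\varepsilon v \theta^{\prime} a^{2}\\ \varepsilon v \theta^{\prime} b^{2} & 1 +v \theta^{\prime} a b \end{pmatrix} \, \text{.} \]
Multiply by $DG(\varepsilon a, b)$ and take the trace.. We see that $\varepsilon \left( \lambda\left( \gamma_{m} \right) +\lambda\left( \gamma_{m} \right)^{-1} \right)$ is a fixed smooth function of $(\varepsilon, v)$, equal to $\kappa (1 +\beta \xi v)$ when $\varepsilon = 0$. It remains to substitute~\eqref{equation:variables} and divide by $\eta$.
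\end{proof}

\begin{claim}
\label{claim:length}
If $\varphi$ is a geodesic flow, then there are a constant $\ell_{0}$ and a smooth function $\Psi$ near the origin of $\R^{2}$ such that
\[ \ell\left( \gamma_{m} \right) = m \ell(\gamma) +\ell_{0} +\mu^{m} \Psi\left( p_{m} \right) \quad \text{and} \quad \Psi(0, u) = \xi \eta_{0}(u) +\frac{\beta \xi^{2}}{2} u \eta_{0}(u)^{2} \, \text{.} \]
\end{claim}

\begin{proof}
On $\Pi$, we can write $\alpha = x \, dy +d\psi$ for a smooth function $\psi$. If a local map $F$ of $\Pi$ is obtained by following the flow during a time $\tau$, then $F^{*} \alpha = \alpha +d\tau$. Hence the function $\tau_{F} = \tau +\psi -\psi \circ F$ satisfies
\[ d\tau_{F} = F^{*}(x \, dy) -x \, dy \, \text{.} \]
The terms in $\psi$ cancel along a periodic orbit, so we may compute periods with $\tau_{P}$ and $\tau_{G}$. By~\eqref{equation:normal}, we have $d\tau_{P} = x y \, \theta^{\prime}(x y) \, d(x y)$. Thus, at each of the $m$ points of $\gamma_{m}$ to which $P$ is applied, $\tau_{P}$ equals
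\[ \ell(\gamma) +\int_{0}^{I(\varepsilon)} s \theta^{\prime}(s) \, ds = \ell(\gamma) +\varepsilon^{2} V(\varepsilon) \, \text{,} \quad \text{with } V \text{ smooth and } V(0) = \frac{\beta \xi^{2}}{2} \, \text{,} \]
evaluated at $\varepsilon = \varepsilon_{m}$. By~\eqref{equation:closing}, we have
\[ \frac{d}{d\varepsilon} \tau_{G}(\varepsilon a, b) = a (\varepsilon b)^{\prime} -\varepsilon a b^{\prime} = a b \, \text{,} \]
so $\tau_{G}(\varepsilon a, b) = \ell_{0} +\varepsilon W(\varepsilon)$, with $W$ smooth and $W(0) = \xi$. Therefore
\[ \ell\left( \gamma_{m} \right) = m \ell(\gamma) +\ell_{0} +\varepsilon_{m} W\left( \varepsilon_{m} \right) +m \varepsilon_{m}^{2} V\left( \varepsilon_{m} \right) \, \text{.} \]
In view of~\eqref{equation:variables}, we can take $\Psi = \eta W(t \eta) +u \eta^{2} V(t \eta)$.
\end{proof}

\subsection{An algebraic relation}

We now bring in the arithmetic hypothesis. Set $\omega(u) = \Theta(0, u)$ if the multipliers are tame, and $\omega(u) = \Psi(0, u)$ otherwise. From here on, we identify smooth functions with their Taylor series at the origin.

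\begin{claim}
\label{claim:relation}
The series $\omega(u)$, $\omega(\mu u)$ and $\omega\left( \mu^{2} u \right)$ are algebraically dependent over $\R$.
\end{claim}

\begin{proof}
Let $\Phi = \Theta$ in the first case, and $\Phi(t, u) = \exp\left( \ell_{0} +t \Psi(t, u) \right)$ in the second. By Claims~\ref{claim:multiplier} and~\ref{claim:length}, the number $\Phi\left( p_{m} \right)$ is respectively
\[ \lambda(\gamma)^{-m} \left( \lambda\left( \gamma_{m} \right) +\lambda\left( \gamma_{m} \right)^{-1} \right) \quad \text{or} \quad \left( e^{\ell(\gamma)} \right)^{-m} e^{\ell\left( \gamma_{m} \right)} \, \text{.} \]
By tameness, it is algebraic, of bounded degree and height $O(m)$. For $j \in \lbrace 0, 1, 2 \rbrace$, define
\[ \Phi_{j}(t, u) = \Phi\left( \mu^{j} t, \mu^{j} (u +j t) \right) \, \text{,} \quad \text{so that} \quad \Phi_{j}\left( p_{m} \right) = \Phi\left( p_{m +j} \right) \, \text{.} \]
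Lemma~\ref{lemma:dependence} provides a real polynomial $Q \neq 0$ such that $Q\left( \Phi_{0}, \Phi_{1}, \Phi_{2} \right) = 0$ in $\R[[t, u]]$.

In the first case, we conclude by setting $t = 0$. In the second case, we have
\[ \Phi_{j} = e^{\ell_{0}} +t \, e^{\ell_{0}} \mu^{j} \omega\left( \mu^{j} u \right) +O\left( t^{2} \right) \, \text{.} \]
Expand $Q$ around the point $\left( e^{\ell_{0}}, e^{\ell_{0}}, e^{\ell_{0}} \right)$, and let $Q_{k}$ be its nonzero homogeneous component of least degree $k$. The vanishing of the coefficient of $t^{k}$ gives
\[ Q_{k}\left( \omega(u), \mu \, \omega(\mu u), \mu^{2} \omega\left( \mu^{2} u \right) \right) = 0 \, \text{,} \]
which is a relation of the required form.
\end{proof}

\subsection{Conclusion}

Suppose that $\beta \neq 0$. We may then use $z = -\beta \xi u$ as a variable. At $t = 0$, the relation~\eqref{equation:eta} reads $\eta_{0} = e^{z \eta_{0}}$. So $T = z \eta_{0}$ satisfies $T = z e^{T}$, and Lagrange inversion identifies it as the tree function
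\[ T(z) = \sum_{k \geq 1} \frac{k^{k -1}}{k!} z^{k} \, \text{.} \]
By Claims~\ref{claim:multiplier} and~\ref{claim:length}, we have, according to the case,
\[ \omega = \kappa \, \frac{z (1 -T)}{T} \quad \text{or} \quad \omega = \xi \, \frac{T (2 -T)}{2 z} \, \text{.} \]
Write $T_{j} = T\left( \mu^{j} z \right)$ for $j \in \lbrace 0, 1, 2 \rbrace$. As $\kappa$ and $\xi$ are nonzero, these formulas show that $T_{j}$ is algebraic over the field generated over $\C$ by $z$ and $\omega\left( \mu^{j} u \right)$. By Claim~\ref{claim:relation}, the field $\C\left( z, T_{0}, T_{1}, T_{2} \right)$ therefore has transcendence degree at most $3$ over $\C$.

Now recall Ax's theorem~\cite{Ax1971}: if $y_{1}, \dotsc, y_{n} \in z \C[[z]]$ are linearly independent over $\Q$, then $\C\left( y_{1}, \dotsc, y_{n}, e^{y_{1}}, \dotsc, e^{y_{n}} \right)$ has transcendence degree at least $n +1$ over $\C$. The series $T_{0}, T_{1}, T_{2}$ are linearly independent, since a relation $\sum_{j} c_{j} T_{j} = 0$ gives $\sum_{j} c_{j} \mu^{j k} = 0$ for all $k \geq 1$. Moreover, $e^{T_{j}} = T_{j}/\left( \mu^{j} z \right)$ lies in $\C\left( z, T_{0}, T_{1}, T_{2} \right)$. So this field has transcendence degree at least $4$, a contradiction.

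Hence $\beta = 0$. This proves Proposition~\ref{proposition:birkhoff}, and with it Theorems~\ref{theorem:maps} and~\ref{theorem:flows}.

\subsection{Sets of lengths}

\begin{proof}[Proof of Theorem~\ref{theorem:lengths}]
Suppose that $\Len(g) \subset \Len(X)$. By Lemma~\ref{lemma:traces}, the family $\left( e^{\ell(\gamma)} \right)$ of $g$ is tame. By Theorem~\ref{theorem:flows}, the metric $g$ is $c^{2}$ times the metric of a hyperbolic surface $Y$, for some $c > 0$. Then $c \cdot \Len(Y) \subset \Len(X)$, so $c$ is an integer by Lemma~\ref{lemma:scaling}. This proves (1).

Suppose now that $\Len(g) = \Len(X)$. The traces of $Y$ have the form $\pm 2 \cosh(\ell/(2 c))$, with $\ell \in \Len(X) \cup \lbrace 0 \rbrace$, so $Y$ is algebraic. Since $c^{-1} \cdot \Len(X) \subset \Len(Y)$, Lemma~\ref{lemma:scaling} shows that $c^{-1}$ is also an integer, and thus $c = 1$.

Finiteness follows from McKean's argument~\cite{McK1972}. In a given genus, the hyperbolic surfaces $Y$ with $\Len(Y) = \Len(X)$ have the same systole, so they can be represented in a compact subset of Teichm\"{u}ller space. A point of this subset is determined by the lengths of a fixed finite family of curves. These lengths are bounded and belong to $\Len(X)$, so they take only finitely many values.
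\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:generic}]
Fix a Teichm\"{u}ller space $\mathcal{T}$ and a real-analytic surface $S$. Let $\mathcal{K}$ be a set of negatively curved metrics on $S$ that is compact for the $C^{\infty}$ topology. We claim that the sets
\begin{align*}
\mathcal{A}(\mathcal{K}) & = \left\lbrace X \in \mathcal{T} : \Len(g) \subset \Len(X) \text{ for some } g \in \mathcal{K} \right\rbrace \, \text{,}\\
\mathcal{B}(\mathcal{K}) & = \left\lbrace X \in \mathcal{T} : \Len(g) = \Len(X) \text{ for some } g \in \mathcal{K} \right\rbrace
\end{align*}
are closed. Indeed, if $X_{n} \rightarrow X$ and $g_{n} \rightarrow g$, then the marked lengths converge uniformly in ratio, and only finitely many free homotopy classes have length below a given bound. So an inclusion between $\Len\left( g_{n} \right)$ and $\Len\left( X_{n} \right)$, in either direction, passes to the limit.

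By Theorem~\ref{theorem:lengths}, if no metric in $\mathcal{K}$ has constant curvature $-1/c^{2}$ with $c$ an integer, then $\mathcal{A}(\mathcal{K})$ contains no algebraic surface, and hence is nowhere dense. Likewise, $\mathcal{B}(\mathcal{K})$ is nowhere dense if no metric in $\mathcal{K}$ is hyperbolic.

By Cauchy's estimates and the Arzel\`{a}--Ascoli theorem, the real-analytic metrics of negative curvature on $S$ form a countable union of compact sets for the $C^{\infty}$ topology. The same is true of the two open subsets obtained by removing the metrics of curvature $-1/c^{2}$ with $c$ an integer, and by removing the hyperbolic metrics. Up to real-analytic diffeomorphism, there is one surface $S$ in each genus. Thus the surfaces $X$ for which the curvature assertion in (1) or (2) fails, for some real-analytic $g$, lie in a countable union of closed nowhere dense subsets of $\mathcal{T}$. We conclude by Baire's theorem, noting that the finiteness argument above applies to every $X$.
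\end{proof}

\end{document}
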